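\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\uu}{{\bf u}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}

\title{The Darrieus--Landau instability of planar flames for the compressible reactive Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study planar flames, or weak deflagrations, of the compressible Navier--Stokes equations with a one-step reaction and an ignition temperature. The transport coefficients depend on the temperature, and no limit is taken in the heat release or the activation energy.

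The normal modes of wave number $k$ and growth rate $\sigma$ solve a differential system of order nine. We construct an Evans function for this system and compute its limit when $k\to0$ with $\sigma/k$ fixed. At any subsonic Mach number, the limit involves the structure of the flame through one number $n$, which measures the response of the burning rate to adiabatic compression. It has a positive root when $n$ lies in an explicit interval containing $0$.

We then prove that every flame of small Mach number $M$ has, for small $k$, a real growth rate $\sigma=u_-(s_{DL}+O(M^2))k+O(k^2)$. Here $u_-$ is the flame speed and $s_{DL}$ is the coefficient predicted by Darrieus and Landau. This holds for every fresh state when the Lewis number is at least one, and for almost every fresh state in general. These flames are also nonlinearly unstable, modulo translations, in all sufficiently wide periodic channels.
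\end{abstract}

\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Darrieus \cite{Da} and Landau \cite{La} predicted that thermal expansion makes a planar flame unstable to long transverse waves. They treated the flame as a discontinuity moving at a prescribed speed in an incompressible ideal fluid. This paper proves the prediction for the equations of a compressible, viscous, heat conducting and reacting gas. We present the model, define the growth rates, and then describe earlier work, the steps of the proof and the results.

\subsection{Physical model}

The unknown $W=(\rho,u,v,T,Y)$ consists of the density, the velocity $\uu=(u,v)$, the temperature and the mass fraction of fuel. It depends on $(x,y)$ and $t$, and solves
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho\uu)=0,\\
\partial_t(\rho\uu)+\dv(\rho\uu\otimes\uu)+\nabla p=\dv\Sigma,\\
\partial_t(\rho E)+\dv((\rho E+p)\uu)=\dv(\Sigma\uu+\kappa\nabla T+qD\nabla Y),\\
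\partial_t(\rho Y)+\dv(\rho Y\uu)=\dv(D\nabla Y)-K\rho Y\varphi(T),
\end{array}\right.
\end{equation}
where
$$p=\rho T,\qquad E=c_vT+\tfrac12|\uu|^2+qY,\qquad \Sigma=\mu(\nabla\uu+\nabla\uu^t)+(\nu-2\mu)(\dv\uu)I .$$
The constants are $\gamma>1$, $c_v=1/(\gamma-1)$, $c_p=\gamma c_v$, $q>0$ and $K>0$. The sound speed is $c=\sqrt{\gamma T}$. The coefficients $\mu,\nu,\kappa,D$ are smooth positive functions of $T$, with $\nu\ge\mu$, and the Lewis number is $\kappa/(c_pD)$. The function $\varphi$ is smooth, zero for $T\le T_i$ and positive for $T>T_i$. Solutions of (\ref{NS}) also solve the three-dimensional system, so it suffices to prove instability in two dimensions.

A \emph{planar deflagration} is a smooth stationary solution $\bar W(x)=(\bar\rho,\bar u,0,\bar T,\bar Y)$ with $\bar\rho,\bar u,\bar T>0$ and $\bar Y\ge0$, such that $\bar W'\to0$ and $\bar W\to(\rho_\pm,u_\pm,0,T_\pm,Y_\pm)$ at $\pm\infty$, with $\rho_\pm>0$ and
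$$Y_->0=Y_+,\qquad 0<T_-<T_i<T_+,\qquad 0<M_\pm:=u_\pm/c_\pm<1 .$$
The fresh gas is at $-\infty$. The mass flux $m=\bar\rho\bar u$ is constant. We write $[u]=u_+-u_-$.

\subsection{Definition of a linear growth rate}

\begin{Definition}
A real number $\sigma>0$ is a growth rate for the wave number $k>0$ if (\ref{NS}), linearized at $\bar W$, has a nonzero solution
\begin{equation}\label{mode}
e^{\sigma t}\big(\hat\rho\cos ky,\ \hat u\cos ky,\ \hat v\sin ky,\ \hat T\cos ky,\ \hat Y\cos ky\big),
\end{equation}
where $\hat W(x)=(\hat\rho,\hat u,\hat v,\hat T,\hat Y)$ and its derivatives decay exponentially at $\pm\infty$.
\end{Definition}
For an expansion ratio $R>1$, the prediction of \cite{Da,La} is $\sigma=s_{DL}u_-k$, where $s_{DL}$ is the positive root of
\begin{equation}\label{DL}
(R+1)s^2+2Rs-R(R-1)=0 .
\end{equation}
In (\ref{NS}) the speed of the flame is not prescribed, and the next definition describes how it is selected. We call \emph{variation} of $\bar W$ a solution $(\hat\rho,\hat u,\hat T,\hat Y)(x)$ of the linearized stationary one-dimensional equations which has finite limits at $\pm\infty$ and whose derivative tends to $0$. For a variation, $\hat m=\bar\rho\hat u+\bar u\hat\rho$ is constant.

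\begin{Definition}\label{deftr}
The deflagration is transversal if every variation with $\hat\rho=\hat T=\hat Y=0$ at $-\infty$ is a multiple of $\bar W'$. Its exponent is then $n=\hat m/m$, computed for a variation such that
\begin{equation}\label{adiab}
\hat\rho=\rho_-,\qquad \hat T=(\gamma-1)T_-,\qquad \hat Y=0\qquad\mbox{at }-\infty .
\end{equation}
\end{Definition}
Transversality makes $n$ unique, and Section \ref{secrate} shows that a variation satisfying (\ref{adiab}) exists. In physical terms, $n=\partial\ln m/\partial\ln\rho_-$ at fixed entropy and composition of the fresh gas.

\subsection{Earlier work, plan and results}

Relation (\ref{DL}) and its diffusive corrections were recovered at zero Mach number by formal expansions for large activation energy \cite{PC,MM}; see \cite{Ra} for a recent account. In a compressible gas, the condition that should replace Landau's constant speed has been debated. Bychkov, Modestov and Marklund \cite{BMM} argue for a constant mass flux, and point out that the answer depends in general on the energy source.

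The rigorous results on transverse instability of flames known to us concern models with constant density \cite{GR,BL}, from which the mechanism of Darrieus and Landau is absent. For (\ref{NS}), Evans functions have been studied for strong detonations \cite{LZ,JLW}. In \cite{LRTZ} the one-dimensional stability of deflagrations, with an artificial viscosity, is reduced to a condition on the Evans function. We know of no earlier proof of the Darrieus--Landau instability for (\ref{NS}).

Our starting point is Lafitte's study of the quasi-isobaric ablation front \cite{Laf}. He takes the normal fluxes as unknowns, connects the solutions across the front with those living on the scale $1/k$, and locates the growth rates from the long-wave limit of the Evans function. We carry out this program for a flame, where it produces a root. The principle that such a limit is an inviscid stability determinant is due to Zumbrun and Serre \cite{ZS} for shocks. A weak deflagration is undercompressive, so its determinant also depends on the profile, and this dependence must be controlled.

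In Section \ref{seclin} we write the normal mode system in the flux unknowns. In Section \ref{secev} we construct the Evans function. Our profiles have exponential tails, so the Fuchsian analysis of \cite{Laf} can be replaced by a decomposition into far field and core, a device used for instance in \cite{LS}. Section \ref{secrate} computes the limit $k\to0$. Section \ref{secslow} proves that slow flames are transversal and have bounded exponent. Section \ref{secnl} proves nonlinear instability, using an energy estimate given in the Annex. The results are as follows.

\begin{theo}\label{main}
Consider the states $(T_-,Y_-)$ with $T_-<T_i<T_b:=T_-+qY_-/c_p$. There is a set of measure zero of such states, empty if $\kappa\ge c_pD$ at all temperatures, outside which the following holds for some $M_0>0$ independent of $K$ and $\rho_-$.
\begin{enumerate}
\item If $K/\rho_-$ is small, there is a planar deflagration with fresh state $(\rho_-,T_-,Y_-)$ and with $M_-^2$ of order $K/\rho_-$.
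\item Every planar deflagration with these values of $T_-,Y_-$ and with $M_-<M_0$ has, for all small $k>0$, a growth rate
$$\sigma(k)=u_-\big(s_{DL}+O(M_-^2)\big)k+O(k^2),$$
where $s_{DL}$ is given by (\ref{DL}) with $R=T_b/T_-$. The constant in $O(k^2)$ depends on the deflagration.
\item Each of these deflagrations is nonlinearly unstable, in the sense of Theorem \ref{nonlin}, in every sufficiently wide periodic channel.
\end{enumerate}
\end{theo}

\begin{theo}\label{fast}
Let $\bar W$ be a transversal planar deflagration, of any Mach number. Let $n_c>0$ be the function of the end states given by (\ref{nc}), and assume that
\begin{equation}\label{range}
1-M_-^{-2}<n<n_c .
\end{equation}
Then for all small $k>0$ there is a growth rate $\sigma(k)$, and $\sigma(k)/k$ converges as $k\to0$ to a positive root of the function $\Delta$ in (\ref{Delta}).
\end{theo}

\begin{theo}\label{nonlin}
Let a planar deflagration have a growth rate for the wave number $k$, and let $\mathcal O=\RR\times(\RR/\frac{2\pi}{k}\mathbb Z)$. For every large integer $j$ there are $\Psi\in H^j(\mathcal O)$, with nonnegative $Y$ component, constants $a_0,C>0$, and sequences $\delta_i\downarrow0$ and $0\le t_i^*\le C|\ln\delta_i|$ such that the solution of (\ref{NS}) with initial value $\bar W+\delta_i\Psi$ exists on $[0,t_i^*]$ and
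$$\inf_{h\in\RR}\|W(t_i^*)-\bar W(\cdot+h)\|_{L^2(\mathcal O)}\ge a_0 .$$
\end{theo}

\paragraph{Remark} Theorem \ref{fast} is a sufficient condition, and we verify its hypotheses only for the slow flames of Theorem \ref{main}. We make no claim when (\ref{range}) fails, or for the exceptional fresh states.

\section{The stationary solution and the linearized system}\label{seclin}

\subsection{Study of the stationary solution}

We omit the bars in this subsection. Set $Z=Y-DY'/m$, $\Pi=u_-+T_-/u_-$ and $h_0=c_pT_-+u_-^2/2+qY_-$. Integrating the conservation laws gives
\begin{equation}\label{prof}
\left\{\begin{array}{ll}
\nu u'=m(u+T/u-\Pi),& \kappa T'=m(c_vT-u^2/2+\Pi u+qZ-h_0),\\[2pt]
DY'=m(Y-Z),& Z'=-KY\varphi(T)/u .
\end{array}\right.
\end{equation}
At the end states the Jacobian matrix is block triangular. The $(u,T)$ block has determinant $m^2c_v(1-M_\pm^{-2})/(\nu\kappa)<0$. At $+\infty$ the $(Y,Z)$ block has determinant $-mK\varphi(T_+)/(Du_+)<0$. Near $-\infty$, $Z$ is constant and the equation for $Y$ has the eigenvalue $m/D$. Hence the profile and all its derivatives converge exponentially at both ends.

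Both end states satisfy $T=u(\Pi-u)$. The concave function $u\mapsto c_pu(\Pi-u)+u^2/2$ has derivative $c_v(c_\pm^2-u_\pm^2)/u_\pm>0$ at $u_\pm$, and its value at $u_+$ exceeds its value at $u_-$ by $qY_-$. Therefore $[u]>0$.

\subsection{Linearization in the flux unknowns}

Write (\ref{NS}) as $\partial_tf(W)+\partial_xF+\partial_yH=S(W)$, where the fluxes $F$ and $H$ include the diffusive terms. For a perturbation (\ref{mode}), the linearizations of $F$ and $\partial_yH$ have the form (\ref{mode}). We call their amplitudes $\hat F$ and $k\hat H$. Let $\cF$ be the linearization of $F$ on perturbations independent of $y$. The normal mode system is
\begin{align}
\hat F&=\cF\hat W+k\big(0,\ -(\nu-2\mu)\hat v,\ \mu\hat u,\ -(\nu-2\mu)\bar u\hat v,\ 0\big),\label{lin1}\\
\hat F'&=(dS-\sigma\,df)\hat W-k\hat H,\label{lin2}
\end{align}
with coefficients evaluated on the profile. We need three facts about its components.
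\begin{itemize}
\item $(\cF\hat W)_3=m\hat v-\mu\hat v'$, and the other rows of $\cF$ do not involve $\hat v$.
\item For $l\ne3$, $\hat H_l$ is a linear combination of $\hat v,\hat v',k\hat u,k\hat T,k\hat Y$.
\item $\hat H_3$ is $k\nu\hat v$ minus the linearization of $p-(\nu-2\mu)\partial_xu$.
\end{itemize}
Take as unknown $X=(\hat F,\hat u,\hat v,\hat T,\hat Y)\in\RR^9$. The first row of (\ref{lin1}) gives $\hat\rho$, and the others give $\hat u',\hat v',\hat Y',\hat T'$ in terms of $X$. Thus (\ref{lin1})--(\ref{lin2}) is equivalent to
\begin{equation}\label{sys}
X'=\cA(x,\sigma,k)X .
\end{equation}
The matrix $\cA$ is real and polynomial in $(\sigma,k)$, and it converges exponentially as $x\to\pm\infty$. By translation invariance, the vector $X^0$ obtained from $\hat W=\bar W'$ with $k=0$ solves (\ref{sys}) for $\sigma=k=0$.

\section{Construction of the Evans function}\label{secev}

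In this section $\bar W$ is transversal and $\sigma=ks$, with $s$ in a compact interval $I\subset(0,\infty)$. Put $\cA_\pm(k,s)=\cA(\pm\infty,ks,k)$.

\subsection{The modes at infinity}

The linearized Euler equations at an end state are, with $\partial$ the derivative in the variable $kx$,
\begin{equation}\label{euler}
\begin{array}{c}
\rho(s+u\partial)\hat u+\partial\hat p=0,\qquad \rho(s+u\partial)\hat v-\hat p=0,\\[2pt]
(s+u\partial)\hat p+\rho c^2(\partial\hat u+\hat v)=0,\qquad (s+u\partial)(\hat p-c^2\hat\rho)=0,\qquad (s+u\partial)\hat Y=0 .
\end{array}
\end{equation}
At $+\infty$ we impose $\hat Y=0$.

\begin{lemma}\label{modes}
\begin{enumerate}
\item For $k=0$, zero is a semisimple eigenvalue of $\cA_\pm$. The kernel consists of the constant states $\hat W$, with $\hat Y=0$ at $+\infty$, and has dimension $5$ at $-\infty$ and $4$ at $+\infty$. Among the other eigenvalues, three are positive at each end, one is negative at $-\infty$, and two are negative at $+\infty$.
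\item For small $|k|$ there are real matrices $\cR_\pm$ and $\cB_\pm$, analytic in $(k,s)$, such that $\cA_\pm\cR_\pm=k\cR_\pm\cB_\pm$. The matrix $\cR_\pm(0,s)$ maps a constant state to its vector $X$, and $\partial\hat W=\cB_\pm(0,s)\hat W$ is the system (\ref{euler}).
\end{enumerate}
\end{lemma}
\paragraph{Proof} For $k=0$ the fluxes $\hat F_1,\dots,\hat F_4$ are constant, and so is $\hat F_5$ at $-\infty$. When these constants vanish, the system consists of the blocks examined after (\ref{prof}) and of $\mu\hat v'=m\hat v$. All these blocks are invertible, and their signs give the first item.

Define $\cR_\pm$ by applying to $\cR_\pm(0,s)$ the spectral projector of $\cA_\pm$ for the eigenvalues near $0$. The restriction of $\cA_\pm$ to the range of this projector vanishes at $k=0$, so it can be written $k\cB_\pm$. In the identity $\cA_\pm\cR_\pm=k\cR_\pm\cB_\pm$, keep the rows of the constant fluxes, divide by $k$ and let $k\to0$. The diffusive fluxes vanish on constant states, so we obtain the conservative form of (\ref{euler}). This system determines $\cB_\pm(0,s)$ because $0<u_\pm<c_\pm$. \hfill$\square$

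\medskip
The eigenvalues of $\cB_\pm(0,s)$ are $-s/u_\pm$ and the two roots of $(s+u_\pm\lambda)^2=c_\pm^2(\lambda^2-1)$. Exactly one eigenvalue is positive. It is simple and equals
$$\lambda_\pm=\frac{M_\pm s/c_\pm+\beta_\pm}{1-M_\pm^2},\qquad\mbox{where}\quad \beta_\pm=\sqrt{1-M_\pm^2+s^2/c_\pm^2}.$$
The others are negative. We put
\begin{equation}\label{Om}
\Omega_\pm=s+u_\pm\lambda_\pm=\frac{s+u_\pm\beta_\pm}{1-M_\pm^2},\qquad\mbox{so that}\quad\beta_\pm=\lambda_\pm-\frac{u_\pm\Omega_\pm}{c_\pm^2}.
\end{equation}
A right eigenvector ${\bf r}$ of $\cB_-(0,s)$ for $\lambda_-$ is the acoustic wave
\begin{equation}\label{right}
\hat u=\lambda_-,\quad \hat v=-1,\quad \hat\rho=\eta\rho_-,\quad \hat T=\eta(\gamma-1)T_-,\quad \hat Y=0,\qquad \eta=-\Omega_-/c_-^2\ne0 .
\end{equation}
A left eigenvector of $\cB_+(0,s)$ for $\lambda_+$ is
\begin{equation}\label{left}
\ell(\hat W)=\frac{s}{u_+}\hat u-\hat v-\frac{\beta_+}{m}\hat p .
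\end{equation}
Indeed $m\ell=-\lambda_+(m\hat u+\hat p)-m\hat v+\Omega_+c_+^{-2}(u_+\hat p+\rho_+c_+^2\hat u)$, and the first three equations of (\ref{euler}) give $\partial\ell=\lambda_+\ell$.

By simplicity, $\lambda_\pm$, ${\bf r}$ and $\ell$ extend analytically to eigenvalues and eigenvectors of $\cB_\pm(k,s)$ for small $|k|$. The other eigenvalues keep a negative real part.

\subsection{Connection across the flame}

Choose $\vartheta>0$ smaller than the rate of convergence of the profile and than the moduli of the nonzero eigenvalues in Lemma \ref{modes}. Let $L^2_\vartheta$ and $H^1_\vartheta$ be the spaces of $z$ such that $e^{\vartheta\sqrt{1+x^2}}z$ belongs to $L^2$ and $H^1$ respectively. Let $\chi_+$ be smooth, equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$, and let $\chi_-=1-\chi_+$. We look for a solution of (\ref{sys}) of the form
\begin{equation}\label{ansatz}
X=\tilde X-\frac\xi kX^0,\qquad
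\tilde X=\chi_-e^{k\lambda_-x}\cR_-{\bf r}+\chi_+\cR_+e^{kx\cB_+}\psi+z,\qquad \int_\RR z\cdot X^0\,dx=0 .
\end{equation}
The unknowns are $(z,\psi,\xi)\in H^1_\vartheta\times\RR^4\times\RR$, and $\xi/k$ represents the displacement of the front. System (\ref{sys}) becomes
\begin{equation}\label{tilde}
\tilde X'-\cA(x,ks,k)\tilde X+\xi\,\frac{\cA(x,ks,k)-\cA(x,0,0)}{k}X^0=0 .
\end{equation}
This equation remains meaningful at $k=0$.

\begin{lemma}\label{limit}
Let $k=0$ and let $(\tilde X,\xi)$ solve (\ref{tilde}), with $\tilde X$ tending to elements of $\ker\cA_\pm$ at $\pm\infty$. Let $\tilde W$ be the corresponding state. Then $\tilde v-\xi\bar u$ is constant, and $W^\sharp=(\tilde\rho,\tilde u-s\xi,\tilde T,\tilde Y)$ is a variation of $\bar W$.
\end{lemma}
\paragraph{Proof} Substitute $X=\tilde X-\xi X^0/k$ in (\ref{lin1})--(\ref{lin2}). The terms of order $1/k$ cancel. With ${\bf e}_l$ the canonical basis of $\RR^5$, the equations at $k=0$ are
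$$\tilde F=\cF\tilde W-\xi\mu\bar u'\,{\bf e}_3,\qquad
\tilde F'=dS\,\tilde W+s\xi f(\bar W)'-\xi\big(\bar p-(\nu-2\mu)\bar u'\big)'{\bf e}_3 .$$
Recall that $\bar p+m\bar u-\nu\bar u'$ is constant. The third row therefore says that $m(\tilde v-\xi\bar u)-\mu(\tilde v-\xi\bar u)'$ is constant. Since $\tilde v-\xi\bar u$ is bounded, it is constant.

The other rows read $(\cF\tilde W)'-dS\,\tilde W=s\xi f(\bar W)'$. For the constant perturbation $\hat u=1$ we have $dS\,{\bf e}_2=0$ and
$$\cF{\bf e}_2=(\bar\rho,\ 2m,\ 0,\ \bar\rho\bar E+\bar p+m\bar u-\nu\bar u',\ \bar\rho\bar Y),$$
so that $(\cF{\bf e}_2)'=f(\bar W)'$. Hence $W^\sharp$ solves the homogeneous equations. \hfill$\square$

\begin{prop}\label{solve}
There is $k_0>0$ such that, for $|k|<k_0$ and $s\in I$, problem (\ref{ansatz})--(\ref{tilde}) has a unique solution $(z,\psi,\xi)$. It is real and analytic in $(k,s)$.
\end{prop}
\paragraph{Proof} The two exponentials in (\ref{ansatz}) solve the limiting systems exactly. For small $|k|$ their contributions to (\ref{tilde}) thus belong to $L^2_\vartheta$ and are analytic in $(k,s)$. The problem has the form $\mathcal T(k,s)(z,\psi,\xi)=(g(k,s),0)$, where $g$ comes from the term containing ${\bf r}$ and
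$$\mathcal T(k,s):H^1_\vartheta\times\RR^4\times\RR\to L^2_\vartheta\times\RR$$
is bounded and analytic. It suffices to prove that $\mathcal T(0,s)$ is invertible.

We use Palmer's theorem \cite{Pa,Sa}. If a continuous matrix $A(x)$ has hyperbolic limits $A_\pm$, then $\frac d{dx}-A:H^1\to L^2$ is Fredholm, with index equal to the unstable dimension of $A_-$ minus that of $A_+$. After conjugation by the weight, the limits are $\cA_--\vartheta$ and $\cA_++\vartheta$. By Lemma \ref{modes} the index is $3-7=-4$. Five more unknowns and one more equation give $\mathcal T(0,s)$ the index $0$.

Let $(z,\psi,\xi)$ be in its kernel. The corresponding $\tilde W$ vanishes at $-\infty$. By Lemma \ref{limit} and transversality, $W^\sharp$ is a multiple of $\bar W'$. Its velocity at $-\infty$ is $-s\xi$, so $\xi=0$, and then $\tilde v=0$. Thus $\tilde X$ is a multiple of $X^0$. This gives $\psi=0$, and the last condition in (\ref{ansatz}) gives $z=0$. \hfill$\square$

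\begin{Definition}
The reduced Evans function is $Ev(k,s)=\ell(k,s)\,\psi(k,s)$.
\end{Definition}
It is the amplitude, in the burnt gas, of the only slow mode which grows at $+\infty$.

\begin{prop}\label{roots}
If $k>0$ is small, $s\in I$ and $Ev(k,s)=0$, then $ks$ is a growth rate for the wave number $k$.
\end{prop}
\paragraph{Proof} The kernel of $\ell$ is the stable subspace of $\cB_+$, so $X$ decays exponentially at $+\infty$. At $-\infty$ we have $X=e^{k\lambda_-x}\cR_-{\bf r}+O(e^{-\vartheta|x|})$ with $0<k\lambda_-<\vartheta$. Hence $X$ decays there too and is not zero. Its derivatives decay by (\ref{sys}), and $\hat W\ne0$ by (\ref{lin1}). \hfill$\square$

\section{The instability growth rate}\label{secrate}

\subsection{The limit of the Evans function}

Introduce the positive numbers
$$b_\pm=c_\pm^2-u_\pm^2,\qquad \alpha_0=\frac{u_+b_-}{b_+}\Big(1+\gamma\frac{[u]}{u_-}\Big),\qquad \alpha_1=\frac{u_+[u]}{b_+}\big(\gamma[u]+u_++u_-\big),$$
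and set
\begin{equation}\label{AB}
A=n(u_++\alpha_1)-\alpha_0,\qquad B=\frac{b_-}{u_-}+\alpha_0-n(2[u]+\alpha_1).
\end{equation}

\begin{prop}\label{disp}
We have $s\,Ev(0,s)=\Delta(s)$, where
\begin{equation}\label{Delta}
\Delta(s)=\Big(\frac{s^2}{u_+}-[u]\Big)\Big(\beta_-+\frac{nu_-\Omega_-}{c_-^2}\Big)+s+\frac{s\Omega_-}{c_-^2}\Big(\beta_+B-\frac{sA}{u_+}\Big).
\end{equation}
\end{prop}
\paragraph{Proof} Apply Lemma \ref{limit} to the solution of Proposition \ref{solve} at $k=0$. By (\ref{right}), $W^\sharp/\eta$ is a variation satisfying (\ref{adiab}). In particular such a variation exists. In this proof, hats denote its limits at $\pm\infty$.

From $\hat m=nm$ we get $\hat u_-=(n-1)u_-$. Since $\eta\hat u_-=\lambda_--s\xi$, relation (\ref{Om}) gives
\begin{equation}\label{xi}
s\xi=\beta_-+nu_-\Omega_-/c_-^2 .
\end{equation}
The variations of the fluxes of mass, momentum and energy are constant, and $\hat Y_\pm=0$. Using $\hat p_-=\rho_-c_-^2$, we obtain
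$$\frac{\hat p_+}{m}+\hat u_++nu_+=\frac{b_-}{u_-}+2nu_-,\qquad c_p\hat T_++u_+\hat u_+=b_-+nu_-^2 .$$
Moreover $T=pu/m$ gives $\gamma\hat T_+=\gamma u_+\hat p_+/m+c_+^2\hat u_+/u_+-nc_+^2$. Eliminating $\hat T_+$ and $\hat p_+$, we find
$$\frac{b_+}{u_+}\hat u_+=(\gamma-1)(b_-+nu_-^2)-\gamma u_+\Big(\frac{b_-}{u_-}+2nu_-\Big)+n(\gamma u_+^2+c_+^2).$$
This is $\hat u_+=A$, and then $\hat p_+=mB$.

The state $\psi=\tilde W(+\infty)$ therefore has normal velocity $s\xi+\eta A$ and pressure $\eta mB$. By Lemma \ref{limit} its tangential velocity is $-1+\xi[u]$. Formula (\ref{left}) yields
$$Ev(0,s)=\Big(\frac{s^2}{u_+}-[u]\Big)\xi+1+\eta\Big(\frac{sA}{u_+}-\beta_+B\Big).$$
We multiply by $s$ and use (\ref{xi}) and $\eta=-\Omega_-/c_-^2$. \hfill$\square$

\subsection{Proof of Theorem \ref{fast}}

The function $\Delta$ is analytic on $[0,\infty)$, and
$$\Delta(0)=-[u]\,\frac{1-M_-^2+nM_-^2}{\sqrt{1-M_-^2}} .$$
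As $s\to\infty$ we have $\beta_\pm\sim s/c_\pm$ and $\Omega_-\sim s/(1-M_-)$. Hence
$$\lim_{s\to\infty}\frac{\Delta(s)}{s^3}=\frac{c_--u_-+nu_-+M_+B-A}{u_+c_-^2(1-M_-)} .$$
By (\ref{AB}), the numerator is a positive multiple of $n_c-n$, where
\begin{equation}\label{nc}
n_c=\frac{c_--u_-+M_+b_-/u_-+(1+M_+)\alpha_0}{(1+2M_+)[u]+(1+M_+)\alpha_1}>0 .
\end{equation}
Under (\ref{range}), $\Delta(0)<0$ and $\Delta(s)>0$ for large $s$. So $\Delta$ changes sign at an isolated zero $s_*>0$. Take for $I$ a neighborhood of $s_*$. For every small $\delta>0$, the numbers $Ev(k,s_*\pm\delta)$ have opposite signs once $k$ is small enough. Thus $Ev(k,\cdot)$ has a zero $s(k)$ which tends to $s_*$, and Proposition \ref{roots} applies. \hfill$\square$

\paragraph{Remark} If $s_*$ is any simple positive zero of $\Delta$, the implicit function theorem gives a growth rate
\begin{equation}\label{simple}
\sigma(k)=s_*k+O(k^2).
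\end{equation}
The jump condition selected by the flame is $\hat m/m=n\hat\rho_-/\rho_-$. Constant mass flux is the case $n=0$, which always satisfies (\ref{range}).

\section{Flames of small Mach number}\label{secslow}

The existence of deflagrations is a classical subject; see \cite{BNS} for constant density and \cite{GS} for (\ref{NS}). With constant density, the flame is unique for Lewis numbers at least one \cite{Ma} and need not be unique below one \cite{Bo}. We need transversality and a description of all slow flames, so we give complete arguments.

Fix $T_-<T_i<T_b$. Use the variable $\tau=mx$, the unknown $w=p_-/\rho$, and the parameters
\begin{equation}\label{par}
\eps=\frac{m^2}{p_-^2}=\frac{\gamma M_-^2}{T_-},\qquad \Lambda=\frac{Kp_-}{m^2}.
\end{equation}
With primes now denoting $d/d\tau$, system (\ref{prof}) becomes
\begin{equation}\label{Pe}
\left\{\begin{array}{l}
\eps\nu w'=T/w-1+\eps(w-T_-),\\
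\kappa T'=c_p(T-T_b)+w-T+qZ-\eps(w-T_-)^2/2,\\
DY'=Y-Z,\qquad Z'=-\Lambda Y\varphi(T)/w .
\end{array}\right.
\end{equation}
For a function $a$ bounded above and below by positive constants, we use the forward average
$$\langle Z\rangle_a(\tau)=\int_\tau^\infty a(\tau')\exp\Big(-\int_\tau^{\tau'}a\Big)Z(\tau')\,d\tau' .$$

\subsection{Uniform bounds}

\begin{lemma}\label{apriori}
For small $\eps$, every planar deflagration satisfies $0<Y\le Z\le Y_-$ and $C^{-1}\le w,T,\Lambda\le C$. Moreover
\begin{equation}\label{av}
c_p(T_b-T)=q\langle Z\rangle_a+O(\eps)\qquad\mbox{for some function } a \mbox{ with } C^{-1}\le a\le C .
\end{equation}
The constants do not depend on $\eps$ or on the deflagration.
\end{lemma}
\paragraph{Proof} The function $Z$ is nonincreasing from $Y_-$ to $0$, and $Y=\langle Z\rangle_{1/D}$. Since the set $Y=Z=0$ is invariant, the first inequalities follow.

Extrema are taken over $[-\infty,+\infty]$, so the derivative vanishes at each of them. At the maximum of $w$, the first equation gives $\eps(w-T_-)<1$, and this bound then holds everywhere. It implies $w-\eps(w-T_-)^2/2\ge-\eps T_-^2/2$. At the maximum of $T$, the second equation now gives $c_vT\le c_pT_b+\eps T_-^2/2$. So $T\le T_M$ for a fixed $T_M$. For small $\eps$ we have $w'<0$ wherever $w=2T_M$, and $w(-\infty)=T_-$. Hence $w\le2T_M$.

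At an interior minimum of $T$ we have $0\le(\kappa T')'=(1-\eps(w-T_-))w'+qZ'$. Thus $w'\ge0$ there, which gives $w-T\le C\eps$. The second equation then yields $T\ge T_--C\eps$, and this bound also holds at $\pm\infty$. Evaluating the first equation at the minimum of $w$ gives $w\ge T_--C\eps$. In particular $T'$ is bounded.

Define $T^*=T+O(\eps)$ by $\int_T^{T^*}\kappa=\eps\nu(T)w^2/2$. Adding $w$ times the first equation to the second, we get
$$\kappa(T^*)\,{T^*}'=c_p(T^*-T_b)+qZ+O(\eps).$$
Since $T^*$ is bounded, (\ref{av}) follows with $a=c_p/\kappa(T^*)$.

At the first point where $T=T_i$ we have $Z=Y_-$. As $|Z'|\le C\Lambda$, (\ref{av}) at this point gives $c_p(T_i-T_-)\le C(\Lambda+\eps)$. This bounds $\Lambda$ from below.

Finally, by (\ref{av}) there is $\tau_1$ with $T(\tau_1)=(T_i+T_b)/2$, and $Z(\tau_1)\ge C^{-1}$. For a small fixed $b>0$, we have $T\ge T_i+C^{-1}$ on $[\tau_1-2b,\tau_1]$ and $Y=\langle Z\rangle_{1/D}\ge C^{-1}$ on $[\tau_1-2b,\tau_1-b]$. Integrating $Z'$ over the last interval gives $Y_-\ge C^{-1}\Lambda$. \hfill$\square$

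\subsection{The limit system}

For $\eps=0$ we have $w=T$ and
\begin{equation}\label{P0}
\kappa T'=P:=c_p(T-T_b)+qZ,\qquad DY'=Y-Z,\qquad Z'=-\Lambda Y\varphi(T)/T .
\end{equation}
The equilibrium $(T_b,0,0)$ is hyperbolic and has a single stable eigenvalue $-r$. With $D$ and $\kappa$ evaluated at $T_b$, this eigenvalue and its direction are given by
\begin{equation}\label{dir}
Dr^2+r=\Lambda\varphi(T_b)/T_b,\qquad Z=(1+Dr)Y,\qquad qZ=(c_p+\kappa r)(T_b-T).
\end{equation}
Follow backwards the branch of the stable manifold on which $Y>0$, as long as $T>T_i$. On it $0<Y<Z$. Also $P>0$, because $P'=c_pP/\kappa+qZ'$ and $P(+\infty)=0$. So $T$ can be used as the variable. With $g=\kappa\varphi/T$ we have
\begin{equation}\label{inT}
\frac{dZ}{dT}=-\frac{\Lambda gY}{P},\qquad \frac{dY}{dT}=\frac{\kappa(Y-Z)}{DP},\qquad \frac12\frac{d(P^2)}{dT}=c_pP-q\Lambda gY .
\end{equation}
Since $qY\le P+c_pT_b$, the last equation shows that $P^2$ is bounded and Lipschitz in $T$, locally uniformly in $\Lambda$. There is no other equilibrium with $T>T_i$, so the branch is defined for all $T\in(T_i,T_b)$. Hence
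$$G(\Lambda,T_b)=\lim_{T\downarrow T_i}Z$$
exists and is continuous in $\Lambda$. It is smooth on the open set of parameters for which the branch crosses $T=T_i$ with $P>0$.

Every root of $G(\Lambda,T_b)=Y_-$ lies in this open set, since there $P=c_p(T_i-T_-)$ at $T=T_i$. Continued backwards, the corresponding orbit stays in the plane $Z=Y_-$ and tends to $(T_-,Y_-,Y_-)$, which is a source in this plane. We call $(T_-,Y_-)$ \emph{regular} if $\partial_\Lambda G\ne0$ at every root.

\begin{lemma}\label{regular}
The roots of $G(\cdot,T_b)=Y_-$ form a nonempty compact subset of $(0,\infty)$. Almost every state $(T_-,Y_-)$ is regular. If $\kappa\ge c_pD$, every state is regular.
\end{lemma}
\paragraph{Proof} The last equation of (\ref{inT}) gives $\sup P^2\le C\Lambda(1+\sup P)$. So $G\to c_p(T_b-T_i)/q<Y_-$ as $\Lambda\to0$. If $G\le Y_-$, then $Z\le Y_-$ on the branch, and the last paragraph of the proof of Lemma \ref{apriori} bounds $\Lambda$. Thus $G>Y_-$ for large $\Lambda$, which proves the first assertion.

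For each $T_b$, the critical values of $G(\cdot,T_b)$ on the open set above have measure zero by Sard's theorem. The nonregular pairs $(T_b,Y_-)$ form a countable union of compact sets. The second assertion follows from Fubini's theorem.

Assume $\kappa\ge c_pD$ and let $\Lambda$ be a root. The function $h=c_p(T-T_b)+qY$ satisfies
$$h'-\frac hD=\Big(\frac{c_p}{\kappa}-\frac1D\Big)P\le0,\qquad h(+\infty)=0 ,$$
so $h\ge0$. Let dots denote derivatives in $\Lambda$ at fixed $T$. From (\ref{inT}),
$$\frac{d\dot Z}{dT}=\frac{q\Lambda gY}{P^2}\dot Z-\frac{g}{P}(Y+\Lambda\dot Y),\qquad
\frac{d\dot Y}{dT}=\frac{\kappa}{DP}\Big(\dot Y-\frac hP\dot Z\Big).$$
By (\ref{dir}) and $\dot r>0$, we have $\dot Z>0$ just below $T_b$. Near $T_b$, $\dot Y$ is bounded and $\int dT/P$ diverges. Therefore
$$\dot Y(T)=\int_T^{T_b}\exp\Big(-\int_T^{T'}\frac{\kappa}{DP}\Big)\frac{\kappa h\dot Z}{DP^2}\,dT' .$$
On any interval $(T,T_b)$ where $\dot Z>0$, we thus have $\dot Y\ge0$ and $d\dot Z/dT\le q\Lambda gYP^{-2}\dot Z$. Since $P>0$ on $[T_i,T_b)$, Gronwall's inequality prevents $\dot Z$ from reaching $0$ as $T$ decreases to $T_i$. Hence $\partial_\Lambda G>0$. \hfill$\square$

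\subsection{Transversality of slow flames}

\begin{prop}\label{slow}
Let $(T_-,Y_-)$ be regular. For small $\eps>0$, the planar deflagrations form, up to translation, finitely many $C^1$ branches $\Lambda=\Lambda(\eps)$, one issuing from each root of $G=Y_-$. They are transversal, and as $\eps\to0$,
$$n=O(1),\qquad T_+=T_b+O(\eps),\qquad u_+/u_-=T_b/T_-+O(\eps).$$
\end{prop}
\paragraph{Proof} \emph{Reduction.} Keep $Y_-$ fixed and treat $(\Lambda,T_-)$ as parameters. We use Fenichel's theorem \cite{Fe}: a compact normally hyperbolic piece of the critical manifold of a smooth slow--fast system perturbs to a locally invariant graph, of class $C^2$ in the slow variables, the parameters and $\eps$. Here the critical manifold is $w=T$, and it is normally attracting. We obtain a graph $w=\Phi(T,Y,Z,\Lambda,T_-,\eps)$, with $\Phi=T$ at $\eps=0$. We take it over a box whose interior contains the ranges given by Lemmas \ref{apriori} and \ref{regular}.

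By invariance of the graph, $\zeta=w-\Phi$ satisfies
$$\eps\zeta'=-\Big(\frac{T}{\nu w\Phi}+O(\eps)\Big)\zeta .$$
For a deflagration, $\zeta$ is bounded as $\tau\to-\infty$, so $\zeta=0$. The same argument applies to the linearization of $\zeta$ along a bounded solution of the linearized system, even when the parameters are varied. Deflagrations and their variations are therefore governed by the reduced system in $(T,Y,Z)$, which is a regular perturbation of (\ref{P0}).

\emph{Existence.} Let $\Lambda_0$ be a root. For nearby parameters the reduced system has a hyperbolic equilibrium $(T_+,0,0)$, with $T_+=T_b+O(\eps)$ and $w_+=T_b+O(\eps)$. The branch $Y>0$ of its stable manifold crosses $T=T_i$ transversally. The value of $Z$ at the crossing is a $C^1$ function $G_\eps(\Lambda,T_-)$ of all the parameters, and it equals $G$ at $\eps=0$. By regularity, $G_\eps=Y_-$ has a unique solution $\Lambda(\eps)$ near $\Lambda_0$.

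The fresh state is an equilibrium of the reduced system and is still a source in the plane $Z=Y_-$. So the orbit tends to it as $\tau\to-\infty$. This orbit is a planar deflagration, and $u_+/u_-=w_+/T_-$.

\emph{There are no other deflagrations.} Take a sequence of deflagrations with $\eps\to0$, translated so that $T$ first equals $T_i$ at $\tau=0$. By Lemma \ref{apriori}, along a subsequence $\Lambda\to\Lambda_0>0$ and the profiles converge locally uniformly to a bounded solution of (\ref{P0}). This solution satisfies $T(0)=T_i$, $Z(0)=Y_-$ and $Y\ge0$. It has $P\ge0$, because $P$ is bounded and $P'\le c_pP/\kappa$, and $P(0)>0$. Hence it tends at $+\infty$ to an equilibrium with $T>T_i$, which must be $(T_b,0,0)$. So $\Lambda_0$ is a root.

By the monotonicity of $Z$ and (\ref{av}), the profiles of the subsequence eventually remain in a small neighborhood of $(T_b,0,0)$ after a fixed value of $\tau$. They lie on the local stable manifold, and so they satisfy $G_\eps(\Lambda,T_-)=Y_-$. Thus they belong to the branch of $\Lambda_0$. The roots are finite in number, since they are isolated and form a compact set.

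\emph{Variations.} Consider a variation with $\hat Y=0$ at $-\infty$. By (\ref{par}) it changes the parameters by $\hat T_-$ and
$$\frac{\hat\eps}{\eps}=2\frac{\hat m}{m}-2\frac{\hat p_-}{p_-},\qquad \frac{\hat\Lambda}{\Lambda}=\frac{\hat p_-}{p_-}-2\frac{\hat m}{m}.$$
The change of the variable $\tau$ adds a multiple of $\tau$ times the derivative of the profile, which tends to $0$ at $\pm\infty$. We obtain a bounded solution of the linearized reduced system, with $\hat Z(-\infty)=0$.

The burnt equilibrium is hyperbolic with one stable direction. So this solution is the derivative of the family of stable orbits with respect to the parameters, plus a multiple of the derivative of the profile. For $\tau\le0$, $\hat Z$ is constant and $Z'=0$. The differential of $G_\eps$ therefore vanishes on $(\hat\eps,\hat\Lambda,\hat T_-)$, that is
$$2\big(\Lambda\partial_\Lambda G_\eps-\eps\partial_\eps G_\eps\big)\frac{\hat m}{m}=\big(\Lambda\partial_\Lambda G_\eps-2\eps\partial_\eps G_\eps\big)\frac{\hat p_-}{p_-}+\partial_{T_-}G_\eps\,\hat T_- .$$
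For small $\eps$ the coefficient on the left is bounded away from $0$. If $\hat\rho_-=\hat T_-=0$, then $\hat m=0$, no parameter varies, and the variation is a multiple of $\bar W'$. This is transversality. Under (\ref{adiab}) we have $\hat p_-=\gamma p_-$, and the same identity gives $n=O(1)$. \hfill$\square$

\subsection{Proof of Theorem \ref{main}}

The exceptional set is the set of nonregular states, which has the stated properties by Lemma \ref{regular}. By (\ref{par}), prescribing $K$ and $\rho_-$ amounts to solving $\eps\Lambda(\eps)=K/(\rho_-T_-)$. On any branch of Proposition \ref{slow} this is possible when $K/\rho_-$ is small. The first item follows.

Write $M=M_-$, $R=T_b/T_-$ and $s=u_-\varsigma$. Since $n=O(1)$, (\ref{AB}) gives $A=O(u_-)$ and $B=c_-^2/u_-+O(u_-)$. In the $C^1$ norm on bounded intervals of $\varsigma$, we have $\beta_\pm=1+O(M^2)$ and $\Omega_-/u_-=\varsigma+1+O(M^2)$. In the same norm, (\ref{Delta}) becomes
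$$\frac{\Delta(u_-\varsigma)}{u_-}=\frac{\varsigma^2}{R}-(R-1)+\varsigma+\varsigma(\varsigma+1)+O(M^2).$$
The leading part is the polynomial (\ref{DL}) divided by $R$. So $\Delta$ has a simple zero $u_-(s_{DL}+O(M^2))$, and (\ref{simple}) gives the second item. A periodic channel of large width $L$ admits the wave number $2\pi/L$, so the third item follows from Theorem \ref{nonlin}. \hfill$\square$

\section{Nonlinear instability}\label{secnl}

We prove Theorem \ref{nonlin}. The combination of Duhamel's formula in a weak norm with an energy estimate in a strong norm goes back to Guo and Strauss \cite{GuS}; see also Grenier \cite{Gr}. The choice of Sobolev index made below avoids any spectral mapping theorem.

Let $\|\cdot\|_j$ be the norm of $H^j(\mathcal O)$. The perturbation $V=W-\bar W$ solves $\partial_tV=\cL V+Q(V)$, where $\cL$ is the linearized operator. For $j\ge4$ and $V$ small in $H^j$, we have $\|Q(V)\|_{j-2}\le C\|V\|_j^2$.

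We use the classical local theory of symmetrizable hyperbolic--parabolic systems \cite{Ka}. For $j\ge4$, $\cL$ generates a strongly continuous semigroup on $H^j$. Small data in $H^j$ give a unique solution which is continuous in time with values in $H^j$, and which can be continued as long as $\|V\|_j$ stays small. The Annex proves the following estimate.

\begin{prop}\label{energy}
Let $j\ge4$ and $\theta>0$. There is $C$ such that, as long as $\|V\|_j$ stays below a small constant,
\begin{equation}\label{en}
\|V(t)\|_j^2\le Ce^{\theta t}\|V(0)\|_j^2+C\int_0^te^{\theta(t-t')}\|V(t')\|_0^2\,dt' .
\end{equation}
The same estimate holds for $\partial_tV=\cL V$, without smallness.
\end{prop}

\subsection{Choice of the initial data}

Let $\sigma$ be the given growth rate and let $\omega_j$ be the exponential growth bound of $e^{t\cL}$ on $H^j$. The normal mode belongs to every $H^j$, so $\omega_j\ge\sigma$. Estimate (\ref{en}) at the order $j+1$, with $\theta=\sigma$, gives $\omega_{j+1}\le\omega_j$. The sequence $\omega_j$ thus has a positive limit. For every large $j$ we can fix $\omega$ with
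$$\omega_{j-2}/2<\omega<\omega_j .$$

By the uniform boundedness principle, there is $\Psi\in H^j$ such that $e^{-\omega t}\|e^{t\cL}\Psi\|_j$ is unbounded. We may assume that its component $\Psi_Y$ is nonnegative. To see this, let $\chi\in C_c^\infty(\RR)$ be nonnegative and equal to $1$ on $[0,1]$, and put
$$\Theta(x)=\sum_{l\in\mathbb Z}\chi(x-l)\sup_{l\le x'\le l+1,\ y}|\Psi_Y(x',y)| .$$
Then $\Theta\ge|\Psi_Y|$, and $\Theta\in H^j$ by the Sobolev inequality on each strip. One of $\Psi+\Theta{\bf e}_5$ and $\Theta{\bf e}_5$ still has the unboundedness property.

Choose $t_i\to\infty$ such that $e^{-\omega t}\|e^{t\cL}\Psi\|_j$ attains its maximum over $[0,t_i]$ at $t_i$. For a small $a>0$, to be fixed independently of $i$, set
$$\delta_i=\frac{a}{\|e^{t_i\cL}\Psi\|_j},\qquad V^L(t)=\delta_ie^{t\cL}\Psi,\qquad N(t)=ae^{-\omega(t_i-t)} .$$
Then
\begin{equation}\label{env}
\|V^L(t)\|_j\le N(t)\quad\mbox{on }[0,t_i],\qquad \|V^L(t_i)\|_j=a .
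\end{equation}
At $t=0$ this gives $\delta_i\|\Psi\|_j\le ae^{-\omega t_i}$. After extracting a subsequence, $\delta_i\downarrow0$ and $t_i\le C|\ln\delta_i|$.

\subsection{End of the proof}

Let $V$ be the solution with $V(0)=\delta_i\Psi$. Suppose that $\|V\|_j\le C_0N$ on a subinterval $[0,t]$ of $[0,t_i]$. Since $2\omega>\omega_{j-2}$, Duhamel's formula in $H^{j-2}$ gives
\begin{equation}\label{duh}
\|V-V^L\|_0\le CC_0^2N^2\qquad\mbox{on }[0,t].
\end{equation}
Estimate (\ref{en}) with $\theta=\omega$ then yields $\|V\|_j\le C_1(1+CC_0^2a)N$, where $C_1\ge1$ is independent of $C_0$, $a$ and $i$. Take $C_0=3C_1$ and $a$ small. The bound improves to $\|V\|_j\le2C_1N$. By continuity, the solution exists on $[0,t_i]$ and satisfies these estimates there.

Let $\cP$ be the orthogonal projection in $L^2(\mathcal O)$ onto the orthogonal complement of $\bar W'$. Write $V^L=\cP V^L+\alpha(t)\bar W'$. Since $\cL\bar W'=0$ and $\bar W'$ belongs to every $H^j$, integration by parts gives $|\alpha'|\le C\|\cP V^L\|_0$.

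Define $b$ by $\max_{[0,t_i]}\|\cP V^L\|_0=ba$. Combined with (\ref{env}), this gives $\|\cP V^L\|_0\le(ba)^{1/4}N^{3/4}$. Integrating the bound on $\alpha'$, we obtain
$$\|V^L(t)\|_0\le Cae^{-\omega t_i}+Cb^{1/4}a\,e^{-3\omega(t_i-t)/4}.$$
We insert this in (\ref{en}) for $V^L$, with $\theta=\omega$ and $t=t_i$. The result is $a^2\le Ca^2(e^{-\omega t_i}+b^{1/2})$. Hence $b\ge b_0$ for large $i$, where $b_0>0$ is independent of $a$. By (\ref{duh}), at some time $t_i^*\le t_i$,
$$\|\cP V(t_i^*)\|_0\ge b_0a-Ca^2,\qquad \|V(t_i^*)\|_0\le C_0a .$$

The profile is not periodic and has different limits at $\pm\infty$, so $\|\bar W(\cdot+h)-\bar W\|_0\ge C^{-1}\min(|h|,1)$. If $|h|\ge C_2a$, with $C_2$ a large constant, it follows that $\|W(t_i^*)-\bar W(\cdot+h)\|_0\ge a$. If $|h|\le C_2a$, then $\|\cP(\bar W(\cdot+h)-\bar W)\|_0\le Ca^2$, and the same distance is at least $b_0a-Ca^2$. For $a$ small, Theorem \ref{nonlin} holds with $a_0=a\min(1,b_0/2)$. \hfill$\square$

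\section{Annex: the energy estimate}

We prove Proposition \ref{energy}. The computation is written for smooth solutions, and the usual regularization extends it to $H^j$. Write $V=(\varrho,U)$, and let ${\bf w}=(w_1,w_2)$ be the velocity part of $U$. With $\rho$, $\uu$, $T$ denoting the full unknowns, (\ref{NS}) becomes
\begin{align*}
&\partial_t\varrho+\uu\cdot\nabla\varrho+\rho\dv{\bf w}+\bar u'\varrho+\bar\rho'w_1=0,\\
&\partial_tU-\mathcal DU+\frac T\rho(\nabla\varrho,0,0)=\mathcal N(x,V,\nabla U).
\end{align*}
Here
$$\mathcal D=\rho^{-1}\operatorname{diag}\big(\mu\nabla^2+(\nu-\mu)\nabla\dv,\ c_v^{-1}\kappa\nabla^2,\ D\nabla^2\big).$$
The function $\mathcal N$ is smooth, has bounded derivatives in $x$, and satisfies $\mathcal N(x,0,0)=0$.

Apply $\partial^\alpha=\partial_x^{l}\partial_y^{j-l}$ and denote the differentiated unknowns by the index $\alpha$. For $\|V\|_j$ small, the Moser product and commutator estimates give
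\begin{align*}
&(\partial_t+\uu\cdot\nabla)\varrho_\alpha+(1+l)\bar u'\varrho_\alpha+\rho\dv{\bf w}_\alpha=g_\alpha,\\
&\partial_tU_\alpha-\mathcal DU_\alpha+\frac T\rho(\nabla\varrho_\alpha,0,0)=h_\alpha,
\end{align*}
with
$$\|g_\alpha\|_0\le C\big(\|U\|_j+\|V\|_{j-1}+\|V\|_j^2\big),\qquad \|h_\alpha\|_0\le C\big(\|U\|_{j+1}+\|V\|_j\big).$$
Introduce the weights $d_l=\bar u^{1+2l}$ and $e_l=d_l\bar\rho^2/\bar T$, and the energy
$$\mathcal E=\|V\|_0^2+\sum_{|\alpha|=j}\int_{\mathcal O}\big(d_l\varrho_\alpha^2+e_l|U_\alpha|^2\big).$$
It is equivalent to $\|V\|_j^2$. Its time derivative contains three terms of top order.
\begin{itemize}
\item The identity $\frac12(d_l\bar u)'=(1+l)\bar u'd_l$ cancels the quadratic terms in $\varrho_\alpha^2$ coming from the left side of the density equation. The remainder is $O(\|V\|_j^3)$.
\item After integration by parts, the coefficient of $\varrho_\alpha\dv{\bf w}_\alpha$ is $e_lT/\rho-d_l\rho$, which is $O(|V|)$. The remaining coupling term is $O(\|V\|_j\|U\|_j)$.
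\item Since $\nu\ge\mu>0$, the operator $\mathcal D$ contributes at most $-C^{-1}\|\nabla U_\alpha\|_0^2+C\|U\|_{j+1}\|U\|_j$.
\end{itemize}
Also $\frac d{dt}\|V\|_0^2\le C\|V\|_2\|V\|_0$. Summing, we obtain
\begin{align*}
\frac{d\mathcal E}{dt}+C^{-1}\|U\|_{j+1}^2\le{}& C\big(\|U\|_{j+1}+\|V\|_j\big)\|U\|_j+C\|V\|_j\|V\|_{j-1}\\
&+C\|V\|_j^2\big(\|V\|_j+\|U\|_{j+1}\big).
\end{align*}
For every $\delta>0$, interpolation gives
$$\|U\|_j\le\delta\|U\|_{j+1}+C_\delta\|V\|_0,\qquad \|V\|_{j-1}\le\delta\|V\|_j+C_\delta\|V\|_0 .$$
With $\delta$ small, Young's inequality leads to
$$\frac{d\mathcal E}{dt}\le\Big(\frac\theta2+C\|V\|_j\Big)\mathcal E+C_\theta\|V\|_0^2 .$$
Gronwall's lemma gives (\ref{en}) as long as $C\|V\|_j\le\theta/2$. For the linearized equation the cubic terms are absent, so no smallness is needed. \hfill$\square$

\end{document}
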